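# Regular foliations of codimension one: transverse structure and Touzet's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Touzet's conjecture for foliations of codimension one, in every dimension: on a rationally connected manifold, a regular foliation of codimension one is a smooth fibration over $\mathbb P^1$ with rationally connected fibres. The main step is a structure theorem on arbitrary compact Kähler manifolds. A regular foliation of codimension one either has a transverse projective structure without poles, or is defined by a closed meromorphic one-form with values in a flat line bundle.

## 1. Introduction

Touzet conjectured that every regular holomorphic foliation on a rationally connected projective manifold has algebraic leaves [Dr, Conjecture 1.1]. In its strong form, the conjecture says that the foliation comes from a smooth morphism with rationally connected fibres [Fi, Conjecture 1.2].

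The conjecture was known in these cases:

- surfaces (Brunella [Br]);
- foliations that are direct summands of $T_X$ (Höring [Hö]);
- rational homogeneous spaces (Ghys [Gh], Lo Bianco–Pereira [LP]);
- weak Fano manifolds (Druel [Dr]);
- foliations of codimension one on threefolds, when $-K_X$ is nef or $K_{\mathcal F}$ is not pseudoeffective (Figueredo [Fi]).

It is still listed as a conjecture in [FMST]. The recent preprints [OA] on split tangent bundles assume a splitting, so they do not cover general foliations. We prove the strong form in codimension one with no further hypothesis.

**Theorem 1.** *Let $X$ be a rationally connected complex projective manifold of dimension at least two, and let $\mathcal F$ be a regular foliation of codimension one on $X$. Then $\mathcal F$ is given by the fibres of a smooth morphism $X\to\mathbb P^1$ with rationally connected fibres.*

Call a possibly singular foliation of codimension one **locally exact** if it is locally defined by $dz$, where $z$ is holomorphic and $dz$ vanishes only in codimension at least two. We call $z$ a **transverse coordinate**, and an expression $v(z)\partial_z$ with $v$ holomorphic a **transverse vector field**. Regular foliations are locally exact. So are foliations with only Morse singularities and, by Malgrange's theorem [Ma], foliations whose singular set has codimension at least three.

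**Theorem 2.** *Let $\mathcal F$ be a locally exact foliation on a connected compact Kähler manifold $X$ of dimension at least two. Then at least one of the following holds.*

**(P)** *There is an atlas of transverse coordinates whose transition maps are Möbius transformations.*

**(V)** *There is a rank one local system of transverse vector fields $v(z)\partial_z$. Thus $\mathcal F$ is defined by the closed meromorphic form $dz/v(z)$, with values in a flat line bundle.*

*In particular, $\mathcal F$ is transversely projective, possibly with poles.*

**Corollary 3.** *If moreover $X$ is simply connected, then $\mathcal F$ is tangent to the fibres of a nonconstant holomorphic map $X\to\mathbb P^1$.*

For regular foliations, a transverse projective structure with poles was known to exist on surfaces [Br, FMP], on homogeneous Kähler manifolds [Gh], when $K_{\mathcal F}\equiv0$ [To1], and when the conormal bundle is pseudoeffective [To2]. Structure results in the presence of a compact leaf are in [CLPT].

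Theorem 2 also proves, for locally exact foliations, the conjecture that a foliation of codimension one is transversely projective or pulled back from a surface (see [CLLPT]). Alternative (P) alone would be false, even on surfaces [FMP]. We do not prove Touzet's conjecture in higher codimension.

**Method.** Our strategy resembles Höring's [Hö]. The obstruction to integrability of a connection is a twisted holomorphic form. Positivity forces it to vanish, for instance through Demailly's theorem [De]. Simple connectedness then turns the flat connection into a fibration.

Höring's connection is a complement to the foliation. We have no complement, so we use connections on bundles of transverse jets, and take the positivity from the normal bundle. The central step, in §5, extends Demailly's integration by parts to a non-holomorphic form with values in formal vector fields.

Other borrowed ideas are the Mumford–Reider method combined with Zariski decomposition [Re, Sa], the Godbillon–Vey formalism [CLLPT], and McDuff's use of ideals in quantum homology [Mc2].

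## 2. Preliminaries

In §§2–6, $(X,\kappa)$ is a connected compact Kähler manifold of dimension $n\ge2$, and $\mathcal F$ is locally exact.

### 2.1. Standard tools

For real $(1,1)$-classes put
$$\xi\cdot\eta=\int_X\xi\wedge\eta\wedge\kappa^{n-2},\qquad \deg\xi=\xi\cdot\kappa,\qquad \mathcal P=\{\xi:\xi^2\ge0,\ \deg\xi\ge0\}.$$
In numerical formulas, line bundles and divisors stand for their classes.

**Hodge index theorem.** The set $\mathcal P$ is a closed convex cone on which the pairing is nonnegative. If $0\ne\xi\in\mathcal P$ and $\xi\cdot\eta=0$, then $\eta^2\le0$, with equality only if $\eta\in\mathbb R\xi$. If $\xi^2>0$, then $\xi^2\eta^2\le(\xi\cdot\eta)^2$ for all $\eta$.

**Line bundles.** If $C$ is a prime divisor and $L|_C$ has a nonzero section, then $L\cdot C\ge0$. Equality holds exactly when the section has no zeros. A line bundle with zero real Chern class has a flat Hermitian metric, and holomorphic forms with values in it are closed.

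**Simpson's theorem** [Si, Theorem 1, Proposition 3.4 and §8]. A stable Higgs bundle $(V,\Phi)$ of rank $r$ satisfies
$$\int_X\bigl(2rc_2-(r-1)c_1^2\bigr)\kappa^{n-2}\ge0.\tag{1}$$
In case of equality, $V$ has a metric whose Chern connection $D$ makes $D+\Phi+\Phi^*$ projectively flat. For a graded Higgs bundle, stability can be tested on graded subsheaves, and the summands are orthogonal.

**Bando–Siu theorem** [BS]. Inequality (1) holds for stable reflexive sheaves. In case of equality, the sheaf is locally free and has a projectively flat Hermitian metric.

### 2.2. Transverse connections

By the factorization theorem of Mattei–Moussu [MM], a holomorphic germ $g$ with $dg\wedge dz=0$ is a holomorphic function of $z$. The meromorphic analogue follows, because the poles of such a germ at $x$ lie in $\{z=z(x)\}$. In particular, two transverse coordinates are related by a biholomorphic germ $z'=\phi(z)$.

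Let $N$ be the normal line bundle, with local frames $\partial_z$. Put
$$\omega=dz\otimes\partial_z\in H^0(X,\Omega_X^1\otimes N),\qquad \alpha=c_1(N).$$
The class $\alpha$ is represented, up to a constant, by the cocycle $d\log\phi'(z)$. This cocycle consists of multiples of $dz$, which gives Bott's vanishing
$$\alpha^2=0.$$

We use two torsors.

- $\mathcal T_1$ is the sheaf of holomorphic connections on $N$ of the form $\partial_z\mapsto p\,dz\otimes\partial_z$. It is a torsor under $N^{-1}$. It has no global holomorphic section if $\alpha\ne0$.
- A section of $\mathcal T_2$ assigns to each transverse coordinate $z$ a local holomorphic function $q_z$ on $X$, subject to
$$q_z=\phi'(z)^2q_{z'}+S\phi(z),\tag{2}$$
where $S\phi$ is the Schwarzian derivative. It is a torsor under $N^{-2}$.

A meromorphic section of a torsor under a line bundle is locally a holomorphic section plus a meromorphic section of that line bundle. It has a well-defined polar divisor.

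A **closed leaf** is a connected reduced divisor $Y$ that is locally of the form $\{z=\text{const}\}$. The bundles $N|_Y$ and $\mathcal O(Y)|_Y$ have the same locally constant transition functions. Hence $Y\cdot C=\alpha\cdot C=0$ for each component $C$ of $Y$. By the Hodge index theorem:

$(*)$ *If $\deg\alpha>0$ and $Y$ is a closed leaf, then $[Y]\in\mathbb R_{>0}\alpha$, and $\alpha\cdot C\ge0$ for every prime divisor $C$.*

**Lemma 2.1.** *Let $q$ be a meromorphic section of $\mathcal T_2$ with $dq_z\wedge dz=0$. The connected components of its polar set are closed leaves. If it has no poles, then (P) holds.*

*Proof.* Locally $q_z$ is a function of $z$, which gives the first claim. If there are no poles, the locally invertible solutions $w(z)$ of $Sw=q_z$ form the required atlas. ∎

## 3. Twisted one-forms and the case $\deg\alpha\le0$

**Lemma 3.1.** *Let $L$ be a line bundle and $0\ne\theta\in H^0(X,\Omega_X^1\otimes L^{-1})$.*

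*(a) If $c_1(L)=\xi+[\Delta]$, with $\Delta$ an effective $\mathbb R$-divisor and $\deg\xi>0$, then $\xi^2\le0$.*

*(b) If $\deg L>0$ and $L^2=0$, then $L$ has a smooth metric with curvature $i\Theta_L=2i\,\theta\wedge\theta^*$. There is also a flat $\mathbb P^1$-bundle with a holomorphic section whose derivative is $\theta$.*

*Proof.* (a) Put $L_j=L^{\otimes j}(-\lfloor j\Delta\rfloor)$, so that $c_1(L_j)=j\xi+O(1)$. Multiplication by $\theta$ maps $L_j$ to $\Omega^1_X\otimes L_{j-1}$. This makes $V=\bigoplus_{j=0}^mL_j$ a graded Higgs bundle.

Its proper saturated invariant graded subsheaves are $\bigoplus_{j\le k}L_j$. Such a subsheaf has slope $\frac k2\deg\xi+O(1)$, and its quotient has slope $\frac{k+1+m}2\deg\xi+O(1)$. So $V$ is stable for large $m$. Inequality (1) reads
$$0\ge\sum_{i<j}(L_i-L_j)^2=\xi^2\sum_{i<j}(i-j)^2+O(m^3).$$
The last sum has order $m^4$, so $\xi^2\le0$.

(b) The graded Higgs bundle $(L\oplus\mathcal O_X,\theta)$ is stable and gives equality in (1). Thus $D+\theta+\theta^*$ is projectively flat. Equating the two diagonal entries of its curvature gives the formula, for the metric on $L=\mathrm{Hom}(\mathcal O_X,L)$. The $(0,1)$-part of the connection preserves $L$, and the second fundamental form of $L$ is $\theta$. So $L$ defines the required section. ∎

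Suppose $\deg\alpha<0$. Apply (b) to $L=N^{-1}$ and $\theta=\omega$. In flat trivializations the section gives transverse coordinates, so (P) holds. This case is in the spirit of [To2].

Suppose $\deg\alpha=0$. Then $\alpha=0$ by the Hodge index theorem, so $N$ is unitary flat and $\omega$ is closed. If $v\partial_z$ is a flat frame, this says that $dz/v$ is closed. Hence $v$ is a function of $z$, and (V) holds.

**In §§4–5 we assume $\deg\alpha>0$.** We separate cases according to the following condition.

**(SP)** *The class $\alpha$ contains a smooth semipositive form that is nonzero on a dense open set.*

## 4. Proof of Theorem 2 when (SP) fails

Assume throughout this section that (SP) fails.

### 4.1. Sections with few poles

**Lemma 4.1.** *Let $L$ be a line bundle with class in $\mathbb R_{>0}\alpha$.*

*(a) Any two nonzero effective divisors with classes in $\mathbb R\alpha$ meet.*

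*(b) $H^0(X,\Omega^1_X\otimes L^{-1})=0$.*

*(c) No extension $0\to L^{-1}\to V\to\mathcal O_X\to0$ is stable.*

*Proof.* In each case we show that a counterexample implies (SP).

(a) After taking multiples, two disjoint such divisors have the same class. Their line bundles then differ by a unitary flat bundle. If $s_1,s_2$ are their defining sections, the weight $\log(|s_1|^2+|s_2|^2)$ has real-analytic semipositive curvature, with class in $\mathbb R_{>0}\alpha$.

(b) Apply Lemma 3.1(b).

(c) Equality holds in (1), so $\mathbb P(V)$ is flat with group $PU(2)$. The section defined by $L^{-1}$ has normal bundle $L$. Pull back the Fubini–Study form by this section. ∎

**Lemma 4.2.** *Let $L$ be a line bundle with $L-c\alpha\in\mathcal P$ for some $c>0$. Every torsor under $L^{-1}$ has a meromorphic section whose polar divisor $B$ satisfies*
$$L-2B\in\mathcal P,\qquad (L-B)\cdot C\le0\quad\text{for each component }C\text{ of }B.\tag{3}$$
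*If $(L-B)\cdot B=0$, then $L(-B)$ is trivial on the possibly nonreduced divisor $B$.*

*Proof.* The torsor is the sheaf of splittings of an extension $0\to L^{-1}\to V\to\mathcal O_X\to0$. If $V$ were stable, (1) would give $L^2\le0$. Our hypothesis and the Hodge index theorem would then give $L\in\mathbb R_{>0}\alpha$, contradicting Lemma 4.1(c).

So $V$ has a saturated invertible subsheaf of degree at least $-\frac12\deg L$. As $\deg L>0$, this subsheaf maps nontrivially to $\mathcal O_X$. It is therefore $\mathcal O(-B)$ with $B\ge0$ and $\deg(L-2B)\ge0$. It defines a meromorphic splitting with polar divisor $B$.

The principal part of that splitting is a section of $L^{-1}(B)|_B$ that vanishes identically on no component. This gives the second assertion of (3) and the last sentence of the lemma. Finally,
$$(L-2B)^2=L^2-4(L-B)\cdot B\ge0.\qquad∎$$

Apply Lemma 4.2 to $\mathcal T_1$ and $\mathcal T_2$. We obtain a meromorphic connection $\nabla^N$ with polar divisor $B_1\ne0$, and a meromorphic section $q$ with polar divisor $B_2$. By (3), $\alpha-B_2\in\mathcal P$.

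Differentiating (2) gives
$$dq_z=\phi'^2\,dq_{z'}+\bigl(2\phi'\phi''q_{z'}+(S\phi)'\bigr)\,dz.$$
Hence the local $N^{-2}$-valued forms $dq_z+r\,dz$, with $r\in\mathcal O(B_2)$, constitute a torsor under $N^{-3}(B_2)$. Lemma 4.2 applies to it with $c=2$. Let $B_3$ be the resulting polar divisor. We obtain
$$\theta\in H^0\bigl(X,\Omega^1_X\otimes N^{-2}(Z)\bigr),\qquad Z=B_2+\max\bigl((B_2)_{\rm red},B_3\bigr),\tag{4}$$
with $\theta\wedge dz=dq_z\wedge dz$. In both cases below we show that $\theta=0$, so that Lemma 2.1 applies.

### 4.2. Some prime divisor $C_0$ has $\alpha\cdot C_0<0$

Let $\mathcal S$ consist of $C_0$ and the components of $B_1,B_2,B_3$. The effective $\mathbb R$-divisors $E$ supported on $\mathcal S$ with $\alpha-E\in\mathcal P$ form a compact set. Choose $E$ maximizing $(\alpha-E)^2$, and put $P=\alpha-E$.

Testing with small multiples of $C_0$ gives $P^2>0$. The first-order conditions at the maximum give $P\cdot C\ge0$ for $C\in\mathcal S$, with equality for components of $E$. Thus $P\cdot E=0$ and $E^2=-P^2$.

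**Claim.** *Suppose $c_1(L)=kP+E'$, where $k>0$ and $E'\ge0$ is supported on $E$. If $B\ge0$ is supported on $\mathcal S$ and satisfies (3), then $B\le E'$.*

Write $B-E'=B_+-B_-$, with $B_\pm$ effective and without common components. Put $x=P\cdot B_+\ge0$. By (3),
$$0\ge(L-B)\cdot B_+\ge kx-B_+^2,\qquad 2x\le2P\cdot B\le kP^2.$$
The Hodge index theorem now gives
$$kxP^2\le B_+^2P^2\le x^2\le\tfrac12kxP^2.$$
So $x=0$ and $B_+^2\ge0$. This forces $B_+=0$, proving the claim.

Applying the claim three times yields
$$B_1\le E,\qquad B_2\le2E,\qquad B_2+B_3\le3E.$$
It follows that $Z+B_1\le4E$. Only the bound $B_2+(B_2)_{\rm red}+B_1\le4E$ needs checking. At a component where $E$ has coefficient $e\ge1$, the left side is at most $3e+1\le4e$. Where $e<1$, the coefficient of $B_1$ is zero and the left side is at most $2B_2\le4E$.

For small $\varepsilon>0$ we therefore have
$$2\alpha-Z=\xi+(\text{effective }\mathbb R\text{-divisor}),\qquad \xi=2(P-E)+\varepsilon B_1.$$
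Since $P\cdot B_1=0$ and $B_1\ne0$, inequality (3) gives $\alpha\cdot B_1\le B_1^2<0$. Thus
$$\xi^2=-4\varepsilon\,\alpha\cdot B_1+\varepsilon^2B_1^2>0,\qquad \xi\cdot P=2P^2>0.$$
In particular $\deg\xi>0$, and Lemma 3.1(a) gives $\theta=0$. By $(*)$ there is no closed leaf. Lemma 2.1 gives (P).

### 4.3. Every prime divisor $C$ has $\alpha\cdot C\ge0$

For a class $\xi\in\mathbb R\alpha$, write $\xi=\ell(\xi)\alpha$. Suppose $L\in\mathbb R_{>0}\alpha$ in Lemma 4.2. Then $\alpha\cdot(L-2B)\ge0$ forces $\alpha\cdot B=0$. Hence $L-2B\in\mathbb R_{\ge0}\alpha$, and
$$[B]\in\mathbb R\alpha,\qquad \ell(B)\le\tfrac12\ell(L),\qquad L(-B)|_B\text{ is trivial}.\tag{5}$$

**Lemma 4.3.** *(a) Nonzero effective divisors with classes in $\mathbb R\alpha$ have connected support and are rational multiples of one another.*

*(b) Let $B$ be such a divisor. Let $M,M'$ be line bundles with classes in $\mathbb R_{>0}\alpha$. If $M$ is trivial on $B_{\rm red}$ and $M'$ is trivial on $B$, then $\ell(B)\le\ell(M)$.*

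*Proof.* (a) Every component of such a divisor is orthogonal to $\alpha$. Each connected part therefore has square zero, so its class lies in $\mathbb R\alpha$. By Lemma 4.1(a) there is only one connected part.

Two such divisors $B,B'$ meet. A component $C$ of $B$ that meets $B'$ is a component of $B'$, because $C\cdot B'=0$. By connectedness and symmetry, the supports agree. Take the largest $t$ with $B-tB'\ge0$. This $\mathbb Q$-divisor has class in $\mathbb R\alpha$ and strictly smaller support, so it is zero.

(b) We first show that $M|_B$ is trivial. Choose $i,j>0$ such that $M^{i}\otimes M'^{-j}$ has zero real Chern class. This unitary flat bundle is trivial on $B_{\rm red}$. By the maximum principle a trivializing section is flat, so the bundle is also trivial on $B$.

Hence $M^i|_B$ has a trivializing section $\sigma$. After rescaling, $\sigma$ restricts on $B_{\rm red}$ to $\sigma_0^i$, where $\sigma_0$ trivializes $M|_{B_{\rm red}}$. The unique local $i$-th roots of $\sigma$ lifting $\sigma_0$ glue and trivialize $M|_B$.

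Put $L=M(B)$. The local lifts to $M^{-1}$ of a trivializing section of $M^{-1}|_B$ form a torsor under $L^{-1}$. By (5), it has a meromorphic section with polar divisor $B'$ satisfying $2\ell(B')\le\ell(M)+\ell(B)$.

If $\ell(B)>\ell(M)$, then $B'=tB$ with $t<1$, by (a). The meromorphic section is then a holomorphic section of $M^{-1}$ that is nonzero along $B_{\rm red}$. This contradicts $\deg M>0$. ∎

By (5), the bundle $M=N(-B_1)$ has positive degree and is trivial on $B_1$. Applying (5) and Lemma 4.3 to $B_2$ and $B_3$ gives
$$\ell(B_2),\ \ell(B_3)\le1-\ell(B_1),\qquad (B_2)_{\rm red}\le B_1.$$
So $Z\le B_1+B_2+B_3$, and
$$\ell(2\alpha-B_1-B_2-B_3)\ge\ell(B_1)>0.$$
Lemma 4.1(b) gives $\theta=0$. If $B_2=0$, Lemma 2.1 gives (P).

Suppose $B_2\ne0$. Then $Y=(B_2)_{\rm red}$ is a closed leaf, and $B_1=bY$ for an integer $b\ge1$. We prove (V) in three steps.

*The pole of $\nabla^N$ is simple.* The bundle $N(-bY)|_Y\cong\mathcal O((1-b)Y)|_Y$ is trivial. If $b\ge2$, apply Lemma 4.3(b) with $B=bY$, $M=\mathcal O((b-1)Y)$ and $M'=N(-bY)$. This gives $b\le b-1$. So $b=1$.

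*The connection $\nabla^N$ is flat.* Its residue is a holomorphic function on $Y$, hence a constant $-c$. Its curvature $\Theta$ is therefore a holomorphic two-form on $X$. By the Poincaré–Lelong formula,
$$\tfrac{i}{2\pi}[\Theta]=\alpha-c[Y].$$
The two sides have different Hodge types, so both vanish. Thus $\Theta=0$ and $c>0$. Near $Y=\{z=0\}$, the nonzero parallel sections are $v\partial_z$, where $v=z^cu(z)$ and $u(0)\ne0$.

*The number $c$ is an integer.* Otherwise $dz/v$ has a unique primitive of the form $h=z^{1-c}\tilde u(z)$, with $\tilde u$ holomorphic. The field $hv\,\partial_z$ is independent of all choices. It is a section of $N$ near $Y$ with divisor $Y$. So $N(-Y)$ is trivial on $kY$ for every $k$, contradicting Lemma 4.3(b).

The parallel sections of $\nabla^N$ are thus holomorphic along $Y$, and they give (V).

## 5. Proof of Theorem 2 when (SP) holds

Let $T\in\alpha$ be a form as in (SP). Since $\alpha^2=0$ and $T\ge0$, we have $T\wedge T=0$. On the dense open set $X^\circ=\{T\ne0\}$, write locally $T=i\tau\wedge\bar\tau$ with $\tau$ of type $(1,0)$. Put $G=\ker\tau\subset T^{1,0}X^\circ$.

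Call a smooth bundle-valued form **aligned** if on $X^\circ$ it is a combination of $1,\tau,\bar\tau,\tau\wedge\bar\tau$. Products and adjoints of aligned forms are aligned. An aligned form of type $(p,q)$ vanishes if $p>1$ or $q>1$.

Call a holomorphic bundle **pure of slope $\mu$** if it has a metric with $\frac i{2\pi}\Theta=\mu T\cdot\mathrm{id}$. Such a metric is Hermite–Einstein. So there is no nonzero map from a pure bundle to a pure bundle of smaller slope. Tensor products of pure bundles are pure, and slopes add. Fix a metric on $N$ with $\frac i{2\pi}\Theta_N=T$.

### 5.1. Two general lemmas

**Lemma 5.1.** *Let $V$ be a Hermitian holomorphic bundle with Chern connection $D=D'+\bar\partial$, and let $\psi$ be a smooth $V$-valued one-form.*

*(a) Suppose $\frac i{2\pi}\Theta_V=\mu T\cdot\mathrm{id}$ with $\mu<0$. Suppose that $\psi$ has type $(1,0)$ with $\bar\partial\psi$ aligned, or that $\psi$ is a harmonic $(0,1)$-form. Then $\psi$ is aligned and $D'\psi=0$.*

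*(b) If $\psi$ has type $(1,0)$, and $\psi$, $\bar\partial\psi$ and $\Theta_V$ are aligned, then $D'\psi=0$.*

*Proof.* Let $\{\ ,\ \}$ be the sesquilinear pairing of $V$-valued forms. Stokes' formula applied to $\{D\psi,\psi\}\wedge\kappa^{n-2}$ gives
$$\int_X\bigl(\{\Theta_V\psi,\psi\}+\{D'\psi,D'\psi\}+\{\bar\partial\psi,\bar\partial\psi\}\bigr)\wedge\kappa^{n-2}=0.$$
The third term vanishes in every case.

In (a), the first term is $2\pi|\mu|\,T\wedge i\{\psi,\psi\}$. For type $(1,0)$, both remaining integrands are nonnegative. For harmonic $\psi$ of type $(0,1)$, the Kähler identities show that $D'\psi$ is primitive, so both are nonpositive. In either case both vanish, which gives the conclusion.

In (b), the first term also vanishes, leaving a positive multiple of $\|D'\psi\|^2$. ∎

**Lemma 5.2.** *Let $W$ be an iterated extension of line bundles with classes in $\mathbb R\alpha$.*

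*(a) $W$ has a filtration by subbundles with pure graded pieces of nonincreasing slopes.*

*(b) Every saturated subsheaf $S\subset W$ with $c_1(S)\cdot\alpha=0$ is a subbundle.*

*Proof.* Let $S$ be as in (b), taking $S=0$ for (a). The degree for the Kähler form $\kappa_m=\kappa+mT$ is
$$\deg_m\xi=\deg\xi+m(n-1)\,\xi\cdot\alpha.$$
Refine the $\kappa_m$-Harder–Narasimhan filtrations of $S$ and $W/S$ to have stable torsion-free quotients. Together they give a filtration $(S_i)$ of $W$ that includes $S$. Since $\deg_mS$ and $\deg_mW$ do not depend on $m$, the numbers $\deg_mS_i$ have a lower bound independent of $m$.

The sheaf $\det S_i$ maps nontrivially to a graded line bundle of an exterior power of $W$. So $c_1(S_i)=\lambda_i-[\Delta_i]$, where $\lambda_i$ lies in a fixed finite subset of $\mathbb R\alpha$ and $\Delta_i$ is an effective divisor. Thus
$$\deg\Delta_i+m(n-1)\,\Delta_i\cdot\alpha$$
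is bounded above, and both terms are nonnegative. Effective divisors of bounded degree have finitely many cohomology classes. Hence $c_1(S_i)\cdot\alpha=0$ for large $m$.

Fix such an $m$, and put $V_i=S_i/S_{i-1}$. Compute intersection numbers with $\kappa_m^{n-2}$; this does not change products with $\alpha$. The Bando–Siu and Hodge index theorems give
$$0=\mathrm{ch}_2(W)=\sum_i\mathrm{ch}_2(V_i)\le\sum_i\mathrm{ch}_2(V_i^{**})\le\sum_i\frac{c_1(V_i)^2}{2\,\mathrm{rk}\,V_i}\le0.$$
Equality holds term by term. So $V_i^{**}$ is a projectively flat Hermitian bundle with first Chern class in $\mathbb R\alpha$. A conformal change of metric shows that it is pure. Also, $V_i=V_i^{**}$ outside an analytic set of codimension at least three.

Removing such a set does not change $H^1$ of a vector bundle [Sch]. Our iterated extension therefore extends to an iterated extension of the $V_i^{**}$ on $X$. By Hartogs' theorem this bundle is $W$, and its subbundles are the $S_i$. This proves (b), and for $S=0$ it proves (a). ∎

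### 5.2. Formal transverse vector fields

For $x\in X$, let $\mathcal W_x$ be the Lie algebra of formal vector fields on the $z$-line at $z(x)$. If $t$ is the displacement from $z(x)$, its elements are series in
$$e_j=t^{j+1}\partial_t\quad(j\ge-1),\qquad [e_i,e_j]=(j-i)e_{i+j}.$$
A change $z'=\phi(z)$ acts by $t'=\phi(z(x)+t)-\phi(z(x))$. Truncating after $e_k$ gives a holomorphic vector bundle $W_k$, filtered with graded pieces $N^{-j}$ for $-1\le j\le k$. We have $\mathcal W=\varprojlim W_k$.

The formula
$$\nabla=d-dz\,\mathrm{ad}(e_{-1})$$
defines a flat connection by derivations of the bracket. A section $\sum v_jt^j\partial_t$ is parallel exactly when $dv_j=(j+1)v_{j+1}\,dz$. So the parallel sections are the Taylor expansions of transverse vector fields. These generate every $W_k$, so $\nabla$ is independent of $z$.

Using a partition of unity, choose a smooth family of formal coordinates with values in $N$ and tangent to the identity. In the frame $\partial_z$ it reads
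$$\zeta=g(x,t)=t+c_1(x)t^2+c_2(x)t^3+\cdots.$$
It identifies $\mathcal W$ smoothly with $\prod_{j\ge-1}N^{-j}e_j$, where now $e_j=\zeta^{j+1}\partial_\zeta$. In this description,
$$\nabla=d+\mathrm{ad}\bigl((d_Xg-g_t\,dz)\,\partial_\zeta\bigr),\tag{6}$$
with $t$ expressed in terms of $\zeta$.

Let $D$ be the product of the Chern connections of the $N^{-j}$. If $D\partial_z=\vartheta\,\partial_z$, then $D=d-\mathrm{ad}(\vartheta e_0)$. We can therefore write globally
$$\nabla=D+\mathrm{ad}(A+U),\qquad A=\sum_{j\ge-1}A_je_j,\qquad U=\sum_{j\ge1}u_je_j,$$
with $A$ of type $(1,0)$ and $U$ of type $(0,1)$. Expanding (6) gives
$$A_{-1}=-\omega,\qquad A_2+u_2\equiv d(c_2-c_1^2)\pmod{dz}.\tag{7}$$
Flatness of $\nabla$ reads
$$D(A+U)+\tfrac12[A+U,A+U]=\Theta_N\,e_0.\tag{8}$$

**We may choose $\zeta$ so that every $u_j$ is harmonic.** Suppose $u_1,\dots,u_{k-1}$ are harmonic. By Lemma 5.1(a) they are aligned, so their wedge products vanish. The $(0,2)$-part of (8) then gives $\bar\partial u_k=0$.

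For a smooth section $c$ of $N^{-k}$, replacing $\zeta$ by $\zeta-c\,\zeta^{k+1}$ replaces $u_k$ by $u_k-\bar\partial c$ and preserves the earlier $u_j$. So we can make $u_k$ harmonic. Each coefficient of $\zeta$ changes only finitely often in this induction.

With this choice, $U$ is aligned and $DU=0$. The $(1,1)$- and $(2,0)$-parts of (8) become
$$\bar\partial_{\mathcal W}A=\Theta_N\,e_0,\qquad D'A+\tfrac12[A,A]=0,\tag{9}$$
where $\bar\partial_{\mathcal W}=\bar\partial+\mathrm{ad}\,U$ is the holomorphic structure of $\mathcal W$. In particular, $\bar\partial_{\mathcal W}A$ is aligned.

Give $W_k$ the direct sum metric. Its Chern connection is $D+\mathrm{ad}\,U-(\mathrm{ad}\,U)^*$. This agrees with $D$ in the directions of $G$, and its curvature is aligned.

Let $S\subset W_k$ be saturated, with second fundamental form $\beta$ where it is a subbundle. Subtracting the Chern–Weil degree formulas for $\kappa+T$ and $\kappa$ gives
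$$2\pi\,c_1(S)\cdot\alpha=-\int_X i\{\beta,\beta\}\wedge T\wedge\kappa^{n-2}.$$
Consequently,
$$c_1(S)\cdot\alpha=0\iff\beta\text{ is aligned}\iff D_\xi\text{ preserves }S\text{ for all }\xi\in G.\tag{10}$$

### 5.3. A parallel Lie algebra

A *finite subbundle* of $\mathcal W$ is a holomorphic vector bundle with compatible maps to the $W_k$ that are subbundle inclusions for large $k$. Call a finite subbundle $\mathfrak g$ **admissible** if:

- it is closed under the bracket;
- $c_1(\mathfrak g)\cdot\alpha=0$;
- $A(\xi)\in\mathfrak g$ for every $\xi\in G$.

**Lemma 5.3.** *There is an admissible subbundle of rank at most three.*

*Proof.* Filter $W_k$ as in Lemma 5.2(a). Let $\mathfrak g_k$ be the subbundle formed by the pieces of nonnegative slope. By comparison of slopes, the projection $W_{k+1}\to W_k$ maps $\mathfrak g_{k+1}$ into $\mathfrak g_k$. Likewise the bracket $W_{k+1}\otimes W_{k+1}\to W_k$ maps $\mathfrak g_{k+1}\otimes\mathfrak g_{k+1}$ into $\mathfrak g_k$.

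Filter $\mathfrak g_k$ by order of vanishing. Its nonzero graded pieces embed in the bundles $N^{-j}$, for $j$ in some set $J\subset\{-1,0,\dots,k\}$. Therefore
$$0\le\deg\mathfrak g_k\le-\Bigl(\sum_{j\in J}j\Bigr)\deg\alpha.\tag{11}$$
This forces $J\subset\{-1,0,1\}$. Thus, for $k\ge1$, the sheaf $\mathfrak g_k$ injects into $W_1$, and $\mathfrak g_{k+1}\to\mathfrak g_k$ is injective.

The ranks are at most three and stabilize. The degrees are then nonincreasing and nonnegative. They lie in a discrete set, because the $c_1(\mathfrak g_k)$ are integral classes on the line $\mathbb R\alpha$. So the maps $\mathfrak g_{k+1}\to\mathfrak g_k$ are eventually isomorphisms. The limit $\mathfrak g$ satisfies the first two conditions.

For the third, split the filtration of $W_k$ orthogonally, with pure pieces $V_i$. Let $A^{(i)}$ be the component of $A$ in $V_i$. By (10), the off-diagonal entries $b_{ij}$ of the Dolbeault operator are aligned. We have
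$$\bar\partial_{V_i}A^{(i)}=(\bar\partial_{\mathcal W}A)^{(i)}-\sum_{j>i}b_{ij}\wedge A^{(j)}.$$
Argue by descending induction over the pieces of negative slope. If the $A^{(j)}$ with $j>i$ are aligned, the right side is aligned by (9). Lemma 5.1(a), applied with the pure metric of $V_i$, shows that $A^{(i)}$ is aligned. Hence $A(G)\subset\mathfrak g_k$ for every $k$. ∎

**Lemma 5.4.** *An admissible subbundle $\mathfrak g$ of minimal rank is preserved by $\nabla$.*

*Proof.* Let $p:\mathcal W\to\mathcal W/\mathfrak g$ be the projection, and put $\Psi=p\circ\nabla|_{\mathfrak g}$. This is a compatible system of holomorphic $\mathcal O_X$-linear maps $\mathfrak g\to\Omega_X^1\otimes(W_k/\mathfrak g)$. Their kernels stabilize to a saturated subsheaf $\mathfrak h\subset\mathfrak g$. We show that $\mathfrak h$ is admissible. It is closed under the bracket, because $\nabla$ acts by derivations.

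We work on the dense open subset of $X^\circ$ where $\Psi$ has its generic rank. Let $\xi,\eta$ be local smooth $(1,0)$-fields, with $\xi\in G$. By (10) and admissibility, both $D_\xi$ and $\nabla_\xi=D_\xi+\mathrm{ad}\,A(\xi)$ preserve $\mathfrak g$.

Give $Q=W_k/\mathfrak g$ the quotient metric. By (10), its curvature is aligned and its Chern connection satisfies $D^Q_\xi\circ p=p\circ D_\xi$. The forms $pA$ and $\bar\partial(pA)$ are aligned. Lemma 5.1(b) gives $(D^Q)'(pA)=0$.

The second equation in (9), evaluated on $(\eta,\xi)$, says
$$\nabla_\eta\bigl(A(\xi)\bigr)=D_\xi\bigl(A(\eta)\bigr)+A([\eta,\xi]).$$
Apply $p$ and use $pA(\xi)=0$. We get
$$\Psi_\eta\bigl(A(\xi)\bigr)=\bigl((D^Q)'(pA)\bigr)(\xi,\eta)=0.$$
Thus $A(G)\subset\mathfrak h$.

If $v$ is a smooth section of $\mathfrak h$, flatness gives
$$\nabla_\eta\nabla_\xi v=\nabla_\xi\nabla_\eta v+\nabla_{[\eta,\xi]}v\in\mathfrak g.$$
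So $\nabla_\xi v\in\mathfrak h$, and then $D_\xi v=\nabla_\xi v-[A(\xi),v]\in\mathfrak h$. By (10), $c_1(\mathfrak h)\cdot\alpha=0$. By Lemma 5.2(b), $\mathfrak h$ is a subbundle. By continuity it is admissible, and minimality gives $\mathfrak h=\mathfrak g$. ∎

### 5.4. Conclusion

Let $\mathfrak g$ be admissible of minimal rank. Its parallel sections form a local system of Lie algebras of transverse vector fields, of rank at most three.

*Rank one.* This is (V).

*Rank two.* Commuting vector fields in one variable are proportional over $\mathbb C$. So the derived algebra has rank one, and it gives (V).

*Rank three.* The flat bundle $\mathfrak g$ has degree zero, so by the argument of (11) it injects into $W_1$. Both bundles have rank three and degree zero, so the injection is an isomorphism. The Lie algebra is therefore transitive at every point. By Lie's classification it equals $\langle\partial_w,w\partial_w,w^2\partial_w\rangle$ in a transverse coordinate $w$, unique up to a Möbius transformation. This is (P).

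*Rank zero.* Now $A$ is aligned, and hence so is $\omega$. Thus every aligned $(1,0)$-form is a multiple of $dz$ on a dense open set. By (9), $D'A=0$. In particular $D'\omega=0$, which means $\vartheta\wedge dz=0$.

If $u_2=0$, put $q_z=6(c_2-c_1^2)$. This is the Schwarzian derivative of $\zeta$ at $t=0$, so it satisfies (2). By (7), $dq_z\wedge dz=0$. In particular $q_z$ is holomorphic, and Lemma 2.1 gives (P).

If $u_2\ne0$, its adjoint $u_2^*$ is an aligned $N^2$-valued $(1,0)$-form with $Du_2^*=0$. It is therefore holomorphic and equals $\sigma\omega$ for some nonzero $\sigma=v\,\partial_z\in H^0(X,N)$. Here we use that $\omega$ vanishes only in codimension at least two. The equations $D'(\sigma\omega)=0$ and $\vartheta\wedge dz=0$ give $dv\wedge dz=0$. So $\sigma$ is a global transverse vector field, and (V) holds.

This completes the proof of Theorem 2. ∎

## 6. Proof of Corollary 3

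In case (P), take the developing map $X\to\mathbb P^1$.

In case (V), the local system is trivial. So $\eta=dz/v(z)$ is a global closed meromorphic form. Its poles lie on disjoint closed leaves $Y_1,\dots,Y_r$, with constant residues $\lambda_k$. If all residues vanish, then $\eta=dg$ for a global meromorphic function $g$. Locally $g$ is a function of $z$, so it defines the required holomorphic map.

Otherwise the residue relation $\sum\lambda_k[Y_k]=0$ gives $r\ge2$. The classes $[Y_k]$ are proportional by the Hodge index theorem. Since $X$ is simply connected, $\mathrm{Pic}(X)$ embeds in $H^2(X,\mathbb R)$. Hence for $k\ge2$ there are holomorphic maps $g_k:X\to\mathbb P^1$ with divisors $m_kY_k-n_kY_1$, where $m_k,n_k>0$.

Subtracting logarithmic forms removes all residues, so
$$\eta=\sum_{k\ge2}\frac{\lambda_k}{m_k}\frac{dg_k}{g_k}+dg,$$
with $g$ holomorphic outside $\bigcup Y_k$. Each $Y_k$ lies in a fibre of $g_2$. A general fibre of $g_2$ is therefore compact and disjoint from all the $Y_k$. The functions $g$ and $g_k$ are locally constant on it, so $\eta$ vanishes on it. Thus $g_2$ is the required map. ∎

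## 7. Proof of Theorem 1

A rationally connected manifold is simply connected and has no nonzero holomorphic forms of positive degree. By Corollary 3 and Stein factorization, $\mathcal F$ is defined by a morphism $f:X\to\mathbb P^1$ with connected fibres. Since $\mathcal F$ is regular, each fibre has the form $mY$ with $Y$ smooth.

### 7.1. The morphism is smooth

Let $m_iY_i$ be the multiple fibres, and let $\gamma_i$ be small loops around their images. As $X$ is simply connected, $\pi_1(X\setminus\bigcup Y_i)$ is normally generated by meridians. This group surjects onto the fundamental group of the punctured base, which is therefore normally generated by the $\gamma_i^{m_i}$.

These elements act trivially on the cohomology of a smooth fibre $M$, because the normalized local base change of order $m_i$ is smooth. So the monodromy is trivial. By the global invariant cycle theorem, $H^*(X,\mathbb Q)\to H^*(M,\mathbb Q)$ is surjective. Hence $h^{k,0}(M)=0$ for $k>0$.

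The normal bundle of $Y_i$ is torsion, so flatness and Riemann–Roch give
$$1=\chi(\mathcal O_M)=\chi(\mathcal O_{m_iY_i})=m_i\,\chi(\mathcal O_{Y_i}).$$
Thus there are no multiple fibres, and $f$ is smooth.

### 7.2. Sections of the relative rational quotient

Take the relative maximal rationally connected fibration [Ko, IV.5], [GHS]:
$$X\overset{\rho}{\dashrightarrow}R\overset{g}{\longrightarrow}\mathbb P^1.$$
Here $R$ is smooth and projective. The map $\rho$ restricts to a proper smooth morphism between dense open sets, with rationally connected fibres. The general fibre of $g$ is not uniruled. In particular, a very general point of $R$ lies on no rational curve contracted by $g$.

**Lemma 7.1.** *A very general point of $R$ lies on a section of $g$.*

*Proof.* Let $y$ be such a point, let $\Sigma=\rho^{-1}(y)$, and let $M$ be the fibre of $f$ containing $\Sigma$. Every rational curve in $M$ that meets $\Sigma$ lies in $\Sigma$.

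A Kähler form makes $f$ a Hamiltonian fibration over $S^2$. We use the following theorem of Seidel and McDuff ([Se], [Mc1]; see [Mc2, §2]). For each section class $s\in H_2(X,\mathbb Z)$, define $a_s\in H_*(M,\mathbb Q)$ by the genus zero Gromov–Witten invariants
$$a_s\cdot c=\langle c\rangle^X_s,\qquad c\in H_*(M,\mathbb Q).$$
Then the sum of the $a_s$, weighted by the corresponding monomials of the Novikov ring $\Lambda$, is a unit in the quantum homology ring $H_*(M)\otimes\Lambda$.

Let $I$ be the image of $H_*(M\setminus\Sigma)$ in $H_*(M)$. By duality, $I$ is the annihilator of the image of $H_*(\Sigma)$ under the intersection pairing.

No connected union of rational curves in $M$ meets both $\Sigma$ and its complement. Hence $\langle a,b,c\rangle^M_\beta=0$ for all $b$ and $\beta$, whenever $a\in I$ and $c$ comes from $\Sigma$. So $I\otimes\Lambda$ is an ideal for the quantum product. It is proper, because $[M]\notin I$.

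A unit does not lie in this ideal. Thus $\langle c\rangle_s^X\ne0$ for some section class $s$ and some $c$ coming from $\Sigma$. There is therefore a genus zero stable map in class $s$ that meets $\Sigma$. It consists of one section and trees of rational curves in fibres. A tree that meets $\Sigma$ lies in $\Sigma$, so the section itself meets $\Sigma$. Its image in $R$ is a section through $y$. ∎

### 7.3. The quotient is a curve

The variety $R$ is rationally connected. The next proposition therefore shows that $\dim R=1$. Then the general fibre of $f$ is rationally connected, and so is every fibre, by deformation invariance [Ko, IV.3.11]. This will finish the proof of Theorem 1.

**Proposition 7.2.** *Let $g:R\to\mathbb P^1$ be a morphism from a rationally connected projective manifold. Suppose that a very general point lies on a section of $g$, and on no rational curve contracted by $g$. Then $\dim R=1$.*

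We use three known results about a projective manifold $R$.

1. A divisor is pseudoeffective if and only if it is nonnegative on all movable curve classes [BDPP].
2. For slopes with respect to a movable class, Harder–Narasimhan filtrations exist and maximal slopes add under tensor products [GKP]. For any foliation, including $T_R$, the part of its filtration with positive slopes is a foliation whose general leaves are algebraic with rationally connected closure [CP, Theorem 1.1].
3. If $K$ is pseudoeffective and $h^0(mK+H)$ is bounded in $m$ for each ample $H$, then $K$ is numerically equivalent to an effective $\mathbb R$-divisor [Na, V.1.11–1.12].

*Proof.* Take a counterexample of minimal dimension $r+1\ge2$, and put $K=K_{R/\mathbb P^1}$.

*Step 1: $K$ is pseudoeffective and has degree zero on free sections.* Suppose $K$ is negative on a movable class. The first Chern class of $\ker dg$ is $-K$ plus an effective divisor, so it is positive on that class. Result 2 then gives rational curves contracted by $g$ through general points, a contradiction. So $K$ is pseudoeffective.

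By hypothesis there is an irreducible covering family of free sections. Let $C$ be a general member. Its normal bundle is nef of degree $-K\cdot C$, while $K\cdot C\ge0$. Hence $K\cdot C=0$. From now on, slopes are taken with respect to $[C]$.

*Step 2: $\mu_{\max}(\Omega_R^1)=-\varepsilon<0$.* Let $\mathcal H\subset T_R$ be the part with positive slopes. The general curve $C$ avoids the locus where $T_R/\mathcal H$ is not locally free. The bundle $(T_R/\mathcal H)|_C$ is nef of nonpositive degree, so it is trivial. It receives no nonzero map from $T_C=\mathcal O(2)$. Thus $C$ is tangent to $\mathcal H$.

If $\mathcal H$ has rank one, its general leaves are sections. Then $R$ is birational over $\mathbb P^1$ to $Q\times\mathbb P^1$, where $Q$ is the space of leaves. The variety $Q$ is rationally connected of positive dimension, contradicting the hypothesis.

If $2\le\mathrm{rk}\,\mathcal H\le r$, a resolution of the closure of a very general leaf is a smaller counterexample, by result 2. Hence $\mathcal H=T_R$, as required.

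*Step 3: a multiple of $K$ is effective.* Fix an ample divisor $H$, and put $L=mK+H$ and $d=H\cdot C$. Filter the trivial bundle $H^0(L)\otimes\mathcal O_R$ by the kernels of its maps to the jet bundles of $L$. The $j$-th graded piece embeds in $\mathrm{Sym}^j\Omega_R^1\otimes L$, so it has slope at most $d-j\varepsilon$.

The pieces with $d-j\varepsilon>-1$ have total rank and total degree bounded above independently of $m$. All other pieces have slope at most $-1$. Since the total degree is zero, $h^0(L)$ is bounded.

By result 3, $K$ is numerically equivalent to an effective $\mathbb R$-divisor. Since its class is rational, the divisor can be chosen rational. As $R$ is simply connected, we get $mK\sim E\ge0$ for some $m>0$. Since $E\cdot C=0$, the general curve $C$ misses $E$.

*Step 4: contradiction.* Take an irreducible component of the cyclic cover defined by $mK\sim E$, and resolve its singularities. We obtain $\pi:R'\to R$, finite étale of some degree $e$ over $R\setminus E$, with $\pi^*K$ effective. Put $g'=g\circ\pi$. Then $K'=K_{R'/\mathbb P^1}$ is effective. The curve $C$ lifts to a free section $C'$ with $K'\cdot C'=0$.

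There is no nonzero holomorphic $r$-form on $R'$. Otherwise the product of its branches would give a nonzero map
$$\mathcal O(-kE)\longrightarrow\mathrm{Sym}^e\Omega_R^r$$
for some $k$. The source has degree zero, which contradicts Step 2.

By Hodge symmetry and Serre duality, $H^1(R',K_{R'})=0$. The Leray spectral sequence gives $H^1(\mathbb P^1,g'_*K_{R'})=0$. The bundle $g'_*K_{R'}$ is nonzero because $K'$ is effective, so it has a summand of degree at least $-1$. Therefore
$$K_{R'}+g'^*(\mathrm{pt})\sim K'-g'^*(\mathrm{pt})$$
is effective. Its degree on the free curve $C'$ is $-1$, a contradiction. ∎
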